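# Thermodynamic Bethe Ansatz and Equilibrium States in Factorizing Scattering Models

Claude

*Autonomous unpublished manuscript*

## 1 Introduction

A quantum field theory, given by its algebras of local observables in the vacuum representation, should determine its own thermodynamics. The local algebras tell us which states can be prepared in a finite region, and the Hamiltonian tells us their energy. Counting these states in a large region should give the pressure, and the most probable ones should be in thermal equilibrium. In the presence of interaction, it is hard to carry out either step.

We consider models in 1+1 dimensions with one massive particle and a factorizing scattering matrix, given by a function $S$ of the rapidity. Following an idea of Schroer, Lechner constructed these models from observables localized in wedges [18]. For regular $S$ with $S(0)=-1$, sufficiently large double cones contain many observables [1]. Cadamuro [9] and Bostelmann and Cadamuro [3] characterized these observables by the analytic properties of their expansion coefficients. All of these results concern the vacuum sector.

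One approach to the thermodynamics is the *thermodynamic Bethe ansatz* of Yang and Yang [21], brought to relativistic models by Zamolodchikov [22]. With $\mu$ the mass and $K=(2\pi i)^{-1}S'/S$, it predicts the pressure $p$ at inverse temperature $\beta$:

$$
\beta p=\frac{\mu}{2\pi}\int\cosh\theta\,\log(1+e^{-\varepsilon(\theta)})\,d\theta,\qquad \varepsilon=\beta\mu\cosh\theta-K*\log(1+e^{-\varepsilon}). \tag{1.1}
$$

The usual derivation places the particles on a circle and postulates quantization conditions for their rapidities. These conditions are only asymptotic, and the operator-algebraic construction does not supply a theory on a circle. There is a rigorous derivation for the nonrelativistic Bose gas [12], and the integral equation itself has been studied mathematically [15, 16]. To our knowledge, (1.1) has not been derived from the local observables of an interacting relativistic model. For many $S$, the equation has no solution at high temperature, which has been interpreted as a Hagedorn transition [10, 20].

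A different approach is due to Buchholz and Junglas [7], who obtain equilibrium (KMS) states from a nuclearity condition. It does not compute the pressure. Moreover, in the present models the nuclearity estimates of [1] require a minimal distance, which is an obstacle at high temperature.

Our task is to derive the thermodynamics from the local algebras alone. We maximize "entropy minus $\beta$ times energy" over all states that are strictly localized in a double cone of length $L$, and prove the following for every regular $S$ with $S(0)=-1$.

- Above a critical value $\beta_*$, the maximum divided by $L$ converges to the value (1.1). Below $\beta_*$ it diverges. Here $\beta_*$ is exactly the threshold for solvability of the Bethe ansatz equation.
- The same formula holds for generalized Gibbs ensembles [19], and the maximizing states have the rapidity distribution predicted by the Bethe ansatz.
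- For every $\beta>\beta_*$, the maximizing states yield translation invariant KMS states.
- In the sinh-Gordon and staircase models $\beta_*=0$, so equilibrium states exist at all temperatures. The pressure obeys the Stefan–Boltzmann law with central charge 1.

The proof has three steps. First, localization restricts the position of each particle to an interval whose length depends on the rapidities of all the others. Together with an exclusion principle, this gives the upper bound. Second, we construct enough states that look like the vacuum outside the double cone. We show that they do so by removing their particles one at a time, starting from the far end. Third, we perturb a maximizing state locally and obtain the KMS condition.

Several ingredients are borrowed. The passage to antisymmetric wave functions, and the use of wedge-local fields to control one rapidity at a time, come from [18]; see also [9]. The picture of scattering as a change of the available length is familiar from hard rods [13]. The use of dissipative perturbations in the third step follows [14].

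This paper is organized as follows. Section 2 fixes the framework and Section 3 discusses the Bethe ansatz equation. We formulate the theorem in Section 4 and prove it in Sections 5–7. Section 8 treats examples, and Section 9 contains the conclusions.

## 2 General definitions

### 2.1 Scattering function and its properties

Throughout, $S$ is bounded and analytic on a strip $-\kappa<\operatorname{Im}\zeta<\pi+\kappa$ with $\kappa>0$ (that is, $S$ is *regular*), and

$$
S(\theta+i\pi)=S(-\theta)=\overline{S(\theta)}=S(\theta)^{-1},\qquad S(0)=-1 .
$$

We write $S=-e^{i\vartheta}$ on $\mathbb R$, with $\vartheta$ smooth and odd, and set $K=\vartheta'/2\pi$. The function $K$ is even, and it is bounded together with all its derivatives. It is nonnegative, because $|S|\le1$ on the physical strip. We also set

$$
E(\theta)=\mu\cosh\theta,\qquad \sigma_0=E/2\pi .
$$

### 2.2 $S$-symmetric Fock space

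The Hilbert space is $\mathcal H=\bigoplus_n\mathcal H_n$, with vacuum $\Omega$ and vacuum state $\omega$. A function $\Psi\in L^2(\mathbb R^n)$ belongs to $\mathcal H_n$ if

$$
\Psi(\dots,\theta_j,\theta_{j+1},\dots)=S(\theta_{j+1}-\theta_j)\,\Psi(\dots,\theta_{j+1},\theta_j,\dots).
$$

For a function $g$, let $\hat g$ act on $\mathcal H_n$ by multiplication with $\sum_jg(\theta_j)$. Thus $N=\hat1$ is the particle number and $H=\hat E$ is the Hamiltonian.

The annihilator $z(g)$ is $\sqrt n$ times the integral against $\bar g$ in the first variable, and $z'(g)$ is the same in the last variable. Their adjoints are $z^\dagger(g)$ and $z'^\dagger(g)$. All four are bounded by $\|g\|(N+1)^{1/2}$.

Let $G_n=\prod_{i<j}e^{i\vartheta(\theta_j-\theta_i)/2}$. Then $\mathcal H_n$ is $G_n$ times the space of antisymmetric functions. On $L^2(\mathbb R)$ we introduce

$$
X=i\,\frac{d}{d\theta},\qquad X^y=X-yE(\theta)\quad(y\in\mathbb R).
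$$

The operator $X^y$ generates boosts about the point $(0,y)$, and is conjugate to $X$ by a multiplication operator. A subscript will indicate the variable on which it acts. Differentiating $G_n$, we find

$$
G_n^*X_1G_n=X_1+\pi\sum_{j>1}K(\theta_1-\theta_j),\qquad
G_n^*X_nG_n=X_n-\pi\sum_{j<n}K(\theta_n-\theta_j). \tag{2.1}
$$

We will often use the Hilbert–Schmidt norm

$$
\|F(X^y)q(\theta)\|_{\rm HS}^2=\tfrac1{2\pi}\|F\|_2^2\,\|q\|_2^2 . \tag{2.2}
$$

### 2.3 Fields and local operators

Let $\mathcal M_y$ be the von Neumann algebra of the left wedge with edge $(0,y)$. Its commutant is the algebra of the opposite wedge. The double cone with base $[-L/2,L/2]$ has the algebra

$$
\mathcal A_L=\mathcal M_{L/2}\cap\mathcal M_{-L/2}' .
$$

We use the following known facts.

**(W1) Wedge-local fields** [8, 18]. For $g\in\operatorname{dom}e^{\pi X^y}$ there is a vector $\tilde g$ with $\|\tilde g\|=\|e^{\pi X^y}g\|$ such that $z(g)+z^\dagger(\tilde g)$ has a closed extension affiliated with $\mathcal M_y$. Here the operator is defined on $\operatorname{dom}N^{1/2}$, and the adjoint of the extension extends the formal adjoint. The same holds with $z'$, $-X^y$ and $\mathcal M_y'$ in place of $z$, $X^y$ and $\mathcal M_y$.

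**(W2) Modular operator** [2, 8]. Let $\Delta$ be the modular operator of $(\mathcal M_0,\Omega)$. If $A\in\mathcal M_0$ and $A_s$ is its translate by $s\ge0$ to the left, then $\Delta^{1/4}A_s\Omega=e^{-sH}\Delta^{1/4}A\Omega$.

**(W3) Nuclearity at large distances** [1]. There is $s_0$ such that $\Xi:A\mapsto\Delta^{1/4}A_{s_0}\Omega$ is a nuclear map $\mathcal M_0\to\mathcal H$. For $s>s_0$, the inclusion $\mathcal M_0\subset\mathcal M_s$ is split and $\Omega$ is cyclic for its relative commutant [6, 18].

**Lemma 2.1.** *For every $\delta>0$ there are $s>0$ and a type I factor $\mathcal N$ with $\mathcal M_0\subset\mathcal N\subset\mathcal M_s$, such that both $\mathcal N$ and $\mathcal N'$ contain a minimal projection with vacuum expectation at least $1-\delta$.*

*Proof.* Let $A\in\mathcal M_0$ and $B\in\mathcal M_0'$. By (W2),

$$
\omega(BA_s)-\omega(B)\omega(A)=\big\langle\Delta^{-1/4}B^*\Omega,\;e^{-(s-s_0)H}(1-|\Omega\rangle\langle\Omega|)\,\Xi(A)\big\rangle .
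$$

We have $\|\Delta^{-1/4}B^*\Omega\|\le\|B\|$. Inserting a nuclear decomposition of $\Xi$, we see that on $\mathcal M_0\vee\mathcal M_s'\cong\mathcal M_0\,\bar\otimes\,\mathcal M_s'$ the vacuum differs from $\omega\otimes\omega$ by at most $Ce^{-\mu s}$ in norm.

Implement this isomorphism by the unitary $W:\mathcal H\to\mathcal H\otimes\mathcal H$ for which $W\Omega$ lies in the natural cone of $\Omega\otimes\Omega$ [11]. Then $\|W\Omega-\Omega\otimes\Omega\|^2\le Ce^{-\mu s}$. Take $\mathcal N=W^*(\mathcal B(\mathcal H)\otimes1)W$, and the projections onto $\Omega$ in the two tensor factors. ∎

## 3 The Bethe ansatz equation

A *driving term* is a function $w\in C^1(\mathbb R)$ with $w\ge cE$ and $|w|+|w'|\le CE$ for some $c,C>0$. The thermal case is $w=\beta E$. We define

$$
Y_0=0,\qquad Y_{k+1}=\log(1+e^{K*Y_k-w}),\qquad P(w)=\lim_{k\to\infty}\int\sigma_0Y_k\in(0,\infty]. \tag{3.1}
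$$

The sequence $Y_k$ increases. Each $Y_k(\theta)$, and hence $P$, is convex and decreasing in $w$.

Suppose that $P(w)<\infty$. Then $Y=\lim Y_k$ is integrable, so $K*Y$ and its derivative are bounded, and

$$
Y=\log(1+e^{-\varepsilon}),\qquad \varepsilon=w-K*Y. \tag{3.2}
$$

In particular $Y\le Ce^{-w}$. Conversely, any integrable solution of (3.2) dominates all $Y_k$, so that $P(w)<\infty$. Thus $P(\beta E)$ is the value (1.1) at the minimal solution if there is one, and is infinite otherwise.

We call $w$ *subcritical* if $P((1-\delta)w)<\infty$ for some $\delta>0$. We set $\beta_*=\inf\{\beta:P(\beta E)<\infty\}$.

Let $h(x)=-x\log x-(1-x)\log(1-x)$. An *admissible density* is a continuous function $r$ of compact support with $0\le r\le\sigma$, where $\sigma=\sigma_0+K*r$. Its Yang–Yang functional is

$$
\mathcal Y(r)=\int\big(\sigma\,h(r/\sigma)-wr\big).
$$

**Lemma 3.1.** *We have $\sup_r\mathcal Y(r)\ge P(w)$, also when $P(w)=\infty$.*

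*Proof.* Take continuous functions $\nu_1,\dots,\nu_k:\mathbb R\to[0,1]$ of compact support. Define $r_j=\nu_j\sigma_{j-1}$ and $\sigma_j=K*r_j$ recursively. Then $r=\sum r_j$ is admissible, with $\sigma=\sum_{j=0}^k\sigma_j$. Concavity of $h$ gives

$$
\mathcal Y(r)\ge\sum_{j=1}^k\int\sigma_{j-1}\big(h(\nu_j)-w\nu_j\big).
$$

By cutting off and using dominated convergence, we may insert $\nu_j=(1+e^{w-K*Y_{k-j}})^{-1}$ on the right. For this choice, $h(\nu_j)-w\nu_j=Y_{k-j+1}-\nu_j\,K*Y_{k-j}$. The $j$-th term therefore equals $\int\sigma_{j-1}Y_{k-j+1}-\int\sigma_jY_{k-j}$, and the sum telescopes to $\int\sigma_0Y_k$. ∎

**Lemma 3.2.** *Let $w$ be subcritical and $\nu=1-e^{-Y}$. The equation $r=\nu(\sigma_0+K*r)$ has a minimal solution $r_w\ge0$, and $\int Er_w<\infty$. If $g\in C^1(\mathbb R)$ is real and $|g|+|g'|\le CE$, then*

$$
\frac{d}{dt}P(w+tg)\Big|_{t=0}=-\int g\,r_w .
$$

*Proof.* Let $Y+D$ be the minimal solution for $(1-\delta)w$. Convexity of $x\mapsto\log(1+e^x)$ gives $D\ge\nu(\delta w+K*D)$. The sequence $r_0=0$, $r_{k+1}=\nu(\sigma_0+K*r_k)$ increases, and

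$$
\delta\int wr_k\le\int r_k\,(D/\nu-K*D)\le\int\sigma_0D<\infty .
$$

Its limit is $r_w$.

The minimal solution for $w+tg$ is pointwise convex in $t$, and is bounded by $Ce^{-cE}$ for small $|t|$. Either of its one-sided derivatives $\dot Y$ at $t=0$ thus satisfies $\dot Y=\nu(K*\dot Y-g)$. Consequently

$$
\int\sigma_0\dot Y=\int(r_w/\nu-K*r_w)\,\dot Y=-\int g\,r_w. \qquad ∎
$$

## 4 The theorem on the thermodynamic limit

### 4.1 Formulate the variational problem

We use the notion of strict localization due to Knight and Licht [17].

**Definition 4.1.** Let $\mathcal S_L$ be the set of density matrices $\rho$ on $\mathcal H$ with $\operatorname{Tr}\rho H<\infty$ that coincide with the vacuum on $\mathcal A_L'=\mathcal M_{-L/2}\vee\mathcal M_{L/2}'$. With $\operatorname{Ent}(\rho)=-\operatorname{Tr}\rho\log\rho$, we set

$$
P_L(w)=\sup_{\rho\in\mathcal S_L}\big(\operatorname{Ent}(\rho)-\operatorname{Tr}\rho\,\hat w\big).
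$$

A family $\rho_L\in\mathcal S_L$ is *asymptotically optimal* if it attains this supremum up to $o(L)$.

The function $P_L(w)$ increases with $L$. For $w=\beta E$, its definition involves only the local algebras, the vacuum and the Hamiltonian.

Let $\mathfrak A$ be the norm closure of the set of operators that belong to some double cone algebra and are norm-smooth under space-time translations. Time translations act continuously on $\mathfrak A$. We write $\alpha_y$ for the spatial translations.

### 4.2 Formulate the theorem

**Theorem 4.2.** *Let $S$ be regular with $S(0)=-1$, and let $w$ be a driving term.*

*(i) If $w$ is subcritical, or if $P(w)=\infty$, then*

$$
\lim_{L\to\infty}\frac{P_L(w)}{L}=P(w).
$$

*In particular, for $w=\beta E$ the limit is given by (1.1) if $\beta>\beta_*$, and is infinite if $\beta<\beta_*$.*

*(ii) If $w$ is subcritical and $\rho_L$ is asymptotically optimal, then for every $g$ as in Lemma 3.2,*

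$$
\lim_{L\to\infty}\frac1L\operatorname{Tr}\rho_L\,\hat g=\int g\,r_w .
$$

*(iii) Let $\beta>\beta_*$ and let $\rho_L$ be asymptotically optimal for $\beta E$. Every weak-$*$ limit point, as $L\to\infty$, of the states*

$$
A\mapsto\frac1L\int_{-L/2}^{L/2}\operatorname{Tr}\big(\rho_L\,\alpha_y(A)\big)\,dy
$$

*is a translation invariant $\beta$-KMS state on $\mathfrak A$.*

Part (i) is proved in Sections 5 and 6, and parts (ii) and (iii) in Section 7. Constants $C$ will be independent of $L$ and of the small parameters $\eta$ and $d$, unless a subscript indicates otherwise.

## 5 Upper bound

In this section we prove the following estimate.

**Proposition 5.1.** *Let $P(w)<\infty$. For small $\eta>0$ and $L\ge L_0(\eta)$, every $\rho\in\mathcal S_L$ satisfies*

$$
\operatorname{Ent}(\rho)\le(1+C\eta)\operatorname{Tr}\rho\hat w+(P(w)+C\eta)L .
$$

For subcritical $w$, we apply this to $(1-\delta)w$ and obtain $\limsup P_L(w)/L\le P((1-\delta)w)$. By convexity, the right-hand side tends to $P(w)$ as $\delta\to0$. This is the upper bound in Theorem 4.2(i).

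We write $\langle\,\cdot\,\rangle=\operatorname{Tr}\rho\,\cdot\,$, and $\rho_n$ for the compression of $\rho$ to $\mathcal H_n$.

### 5.1 Bounds from localization

**Lemma 5.2.** *Let $\rho\in\mathcal S_L$, let $F$ and $q$ be bounded real functions, and let $y=-L/2$. Then*

$$
n\operatorname{Tr}\big(\rho_n\,F(X_1^y)\,q(\theta_1)^2F(X_1^y)\big)\le\langle N+1\rangle\,\|q\|_2^2\int e^{2\pi x}F(x)^2dx .
$$

*The same holds with $-X_n^{L/2}$ and $\theta_n$ in place of $X_1^y$ and $\theta_1$.*

*Proof.* Let $T$ be the closed operator in (W1). The state $\rho$ agrees with $\omega$ on the spectral projections of $T^*T$, so $\langle T^*T\rangle=\|T\Omega\|^2=\|\tilde g\|^2$. Writing $z(g)=T-z^\dagger(\tilde g)$ gives

$$
\langle z^\dagger(g)z(g)\rangle\le4\langle N+1\rangle\,\|e^{\pi X^y}g\|^2 .
$$

Insert $g=F(X^y)qe_i$ for an orthonormal basis $e_i$, sum over $i$, and use (2.2). The second statement follows in the same way from $z'$. ∎

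### 5.2 Divide the rapidity axis into cells

Let $d\le\eta^2$ and $\theta_a=ad$ for $a\in\mathbb Z$. Choose smooth real functions $\chi_a$, translates of one another, with $\sum_a\chi_a^2=1$. We take $\chi_a$ supported in the interval $I_a$ of length $(1+\eta)d$ centred at $\theta_a$.

The map $f\mapsto(\chi_af)_a$ is an isometry. Removing the factors $G_n$ and applying this isometry in each variable, we embed $\mathcal H$ in the fermionic Fock space over $\bigoplus_aL^2(I_a)$.

There we measure the occupation numbers $\mathbf N=(N_a)$ of the cells. This yields probabilities $p_{\mathbf N}$ and conditional states $\rho_{\mathbf N}$. Since the measurement does not decrease the entropy,

$$
\operatorname{Ent}(\rho)\le\operatorname{Ent}(p)+\sum_{\mathbf N}p_{\mathbf N}\operatorname{Ent}(\rho_{\mathbf N}). \tag{5.1}
$$

The bound on $w'$ gives

$$
\sum_{\mathbf N}p_{\mathbf N}\sum_aw(\theta_a)N_a\le(1+Cd)\langle\hat w\rangle. \tag{5.2}
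$$

Comparing $p$ with the distribution proportional to $\exp(-\eta\sum_aw(\theta_a)N_a)$, we obtain

$$
\operatorname{Ent}(p)\le C\eta\langle\hat w\rangle+C_{\eta,d}. \tag{5.3}
$$

### 5.3 Entropy at fixed occupation numbers

Fix a smooth function $u\ge0$ with $u(x)=0$ for $x\ge0$ and $u(x)=|x|^{1/3}$ for $x\le-1$. Note that $u',u''\in L^2$ and $u(x)\le C|x|$.

For given $\mathbf N$ with $n=\sum_aN_a$, we set $\tau=\eta(L+n)$, $c_a=\cosh^{-2}\theta_a$, and

$$
W_a=\tfrac L2E(\theta_a)+\pi\sum_bK(\theta_a-\theta_b)N_b,\qquad
v_a(x)=u\Big(\frac{W_a+x}{\tau}\Big)^2+u\Big(\frac{W_a-x}{\tau}\Big)^2 .
$$

The function $v_a$ vanishes on $[-W_a,W_a]$, which will turn out to be the range of $X$ available in cell $a$. Put $k_a(x)=\varepsilon(\theta_a)+c_av_a(x)$.

The one-particle density matrix of $\rho_{\mathbf N}$ is diagonal in $a$. Let $e_i\in L^2(I_a)$ be its eigenvectors and $\lambda_i\in[0,1]$ its eigenvalues. Subadditivity of the entropy over fermionic modes gives $\operatorname{Ent}(\rho_{\mathbf N})\le\sum_ih(\lambda_i)$.

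Use $h(\lambda)\le\lambda t+\log(1+e^{-t})$ with $t=\langle e_i,k_a(X)e_i\rangle$, then Jensen's inequality and (2.2). The result is

$$
\operatorname{Ent}(\rho_{\mathbf N})\le\sum_a\varepsilon(\theta_a)N_a+V_{\mathbf N}+\sum_a\frac{|I_a|}{2\pi}\int\log(1+e^{-k_a(x)})\,dx .
$$

Here $V_{\mathbf N}$ is the expectation in $\rho_{\mathbf N}$ of the second quantization of $\bigoplus_ac_av_a(X)$. The integral is at most

$$
2W_aY(\theta_a)+C\tau e^{-\varepsilon(\theta_a)}\cosh^3\theta_a .
$$

For small $d$, the sums over $a$ are Riemann sums, and they converge uniformly in $b$ because $K$ and $K'$ are bounded. The last term in the entropy bound is therefore at most

$$
LP(w)+\sum_bN_b\,(K*Y)(\theta_b)+C\eta(L+n).
$$

Now the Bethe ansatz equation $\varepsilon+K*Y=w$ gives

$$
\operatorname{Ent}(\rho_{\mathbf N})\le\sum_aw(\theta_a)N_a+LP(w)+C\eta(L+n)+V_{\mathbf N}. \tag{5.4}
$$

### 5.4 Estimate the confining term

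It remains to bound $\sum p_{\mathbf N}V_{\mathbf N}$. We treat the first summand of $v_a$. The second is handled in the same way, using the last variable.

Fix $n$ and let $A=G_n^*X_1^{-L/2}G_n$. Define a map into a direct sum of copies of $L^2(\mathbb R^n)$, and an operator on that direct sum, by

$$
\iota\psi=\big(c_{a_1}^{1/2}\chi_{a_1}(\theta_1)\cdots\chi_{a_n}(\theta_n)\,\psi\big)_{a_1,\dots,a_n},\qquad B=\bigoplus_{a_1,\dots,a_n}(X_1+W_{a_1}).
$$

In each summand, $W_{a_1}$ is computed from the occupation numbers of $(a_1,\dots,a_n)$. By (2.1) and the bound on $K'$,

$$
\|B\iota-\iota A\|\le Cd(L+n)+C_{\eta,d}.
$$

Duhamel's formula gives $\|e^{itB}\iota-\iota e^{itA}\|\le|t|\,\|B\iota-\iota A\|$. By Fourier transformation, for $f\in C_c^\infty(\mathbb R)$,

$$
\|f(B/\tau)\iota-\iota f(A/\tau)\|\le C\,(\|f'\|_2+\|f''\|_2)\,\tau^{-1}\|B\iota-\iota A\| .
$$

We apply this to smooth truncations of $u$, for which the two norms remain bounded. For large $L$, the right-hand side is then at most $C\eta$.

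Moreover $\iota^*\iota=q(\theta_1)^2$, where $q^2=\sum_ac_a\chi_a^2$ and $\|q\|_2\le C$. Use antisymmetry and Lemma 5.2, and remove the truncation by Fatou's lemma. The contribution of the $n$-particle sector is then at most

$$
C\tau^{-2}\langle N+1\rangle+C\eta^2\,n\operatorname{Tr}\rho_n .
$$

Summing over $n$ gives

$$
\sum_{\mathbf N}p_{\mathbf N}V_{\mathbf N}\le\frac{C\langle N+1\rangle}{\eta^2L}+C\eta^2\langle N\rangle. \tag{5.5}
$$

Since $N\le C\hat w$, Proposition 5.1 follows from (5.1)–(5.5). ∎

## 6 Lower bound

By Lemma 3.1, the following statement completes the proof of Theorem 4.2(i).

**Proposition 6.1.** *For every admissible density $r$, we have $\liminf P_L(w)/L\ge\mathcal Y(r)$.*

Constants may now depend on $r$. We choose $\eta$ small, then $d\le\eta^3$ small, and finally $L$ large. The constants in $O(L^{-\infty})$ may depend on $\eta$ and $d$.

### 6.1 Define the trial states

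Let $I_a=(\theta_a-d/2,\theta_a+d/2)$ for the finitely many $\theta_a=ad$ in $\operatorname{supp}r$. Put $\ell=(1-\eta)d$. Choose a real $\chi\in C_c^\infty(-d/2,d/2)$ with $\sum_k\chi(\theta+k\ell)^2=1$. The functions

$$
e_{a,x}(\theta)=\ell^{-1/2}\chi(\theta-\theta_a)\,e^{-ix\theta},\qquad x\in\tfrac{2\pi}{\ell}\mathbb Z,
$$

are orthonormal.

Let $J=\lceil1/\eta\rceil$. Divide $[-\pi L\sigma(\theta_a),\pi L\sigma(\theta_a)]$ into $J$ equal intervals $D_{a,1},\dots,D_{a,J}$, numbered from left to right. We call $b=(a,j)$ a *block* and $j$ its *slice*.

Let $V_b$ be spanned by those $e_{a,x}$ with $x\in D_{a,j}$ at distance at least $\eta^2L$ from the end points. Discarding at most one function per block, we may assume that $\dim V_b=M_a$ is independent of $j$. Then

$$
M_a=(1+O(\eta))\,Ld\,\sigma(\theta_a)/J .
$$

We put $n_a=\lfloor M_ar(\theta_a)/\sigma(\theta_a)\rfloor$ particles into each block $(a,j)$. Let $\mathcal V$ be the resulting space of antisymmetric functions, multiplied by the appropriate $G_n$. Stirling's formula gives

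$$
\log\dim\mathcal V=L\int\sigma h(r/\sigma)+O(\eta L),\qquad
\langle\Psi,\hat w\Psi\rangle=L\int wr+O(\eta L) \tag{6.1}
$$

for unit vectors $\Psi\in\mathcal V$. All these vectors have spectral support for $H$ within $O(dL)$ of a common value $E_0\le CL$. We will also need

$$
\Lambda_a:=\pi\sum_{a'}K(\theta_a-\theta_{a'})\,Jn_{a'}=\pi L\,(K*r)(\theta_a)+O(\eta L). \tag{6.2}
$$

### 6.2 Remove one particle

We regard $\mathcal H_n$ as a subspace of $\mathcal H_{n-1}\otimes L^2(\mathbb R)$. In the following matrix elements, $A$ is compressed to $\mathcal H_n$ or to $\mathcal H_{n-1}$ as appropriate.

**Lemma 6.2.** *Let $A\in\mathcal M_y$, $\Psi\in\mathcal H_n$ and $\Phi\in\mathcal H_{n-1}\otimes L^2(I)$ have norm at most 1, where $|I|\le1$. Let $Q=1_{[t,\infty)}(X^y)$, acting on the last variable. Then*

$$
|\langle Q\Phi,A\Psi\rangle-\langle Q\Phi,(A\otimes1)\Psi\rangle|\le Ce^{-\pi t}.
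$$

*Proof.* Write $\Phi=\sum_i\Phi_i\otimes e_i$ in an orthonormal basis of $L^2(I)$, and let $g_i=Qe_i$. The difference equals

$$
n^{-1/2}\sum_i\langle\Phi_i,[z'(g_i),A]\Psi\rangle .
$$

By (W1), we may replace $z'(g_i)$ by $-z'^\dagger(\tilde g_i)$. The sum is therefore bounded by $C\sum_i\|\Phi_i\|\,\|e^{-\pi X^y}g_i\|$. The claim follows from the Cauchy–Schwarz inequality and (2.2). ∎

### 6.3 Remove all particles

**Lemma 6.3.** *There is a constant $C_1$ such that, with $L'=(1+C_1\eta)L$,*

$$
|\langle\Psi,A\Psi\rangle-\omega(A)|\le O(L^{-\infty})\,\|A\|
$$

*for all unit vectors $\Psi\in\mathcal V$ and all $A$ in $\mathcal M_{-L'/2}$ or in $\mathcal M_{L'/2}'$.*

*Proof.* Let $y=-L'/2$, and let $A\in\mathcal M_y$ with $\|A\|\le1$. We remove the particles one at a time in a fixed order of the blocks, always from the highest occupied slice.

We claim that after $k$ steps it suffices to consider unit vectors of the form

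$$
\Psi=G_n\,U^{\otimes n}\psi,\qquad U(\theta)=\prod_{i=1}^ke^{i\vartheta(t_i-\theta)/2}. \tag{6.3}
$$

Here $n$ is the number of remaining particles, $\psi$ is antisymmetric with $n_b$ particles in $V_b$, and $t_i$ lies in the cell of the $i$-th removed particle. This is true for $k=0$.

*Decomposition according to the last variable.* Let $\Pi_b$ be the projection onto $V_b$ in the last variable, and set $\Psi^b=G_nU^{\otimes n}\Pi_b\psi$. Then

$$
\Psi=\sum_b\Psi^b,\qquad \|\Psi^b\|^2=n_b/n,
$$

and the projection of $\Psi^b$ onto $\mathcal H_n$ is $(n_b/n)\Psi$. For $b=(a,j)$, we have $\Psi^b\in\mathcal H_{n-1}\otimes L^2(I_a)$.

*Position of the last particle.* Let $\Lambda_a'$ be the sum (6.2), taken over the remaining particles only. Put

$$
s_a=\Lambda_a-2\Lambda_a'-yE(\theta_a).
$$

As a function of $\theta_n$, the vector $\Psi^b$ is a combination of the $e_{a,x}\in V_b$, multiplied by a phase. Applying $X_n^y$ to this phase produces the factor

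$$
\pi\sum_iK(t_i-\theta_n)-\pi\sum_{i<n}K(\theta_n-\theta_i)-yE(\theta_n)=s_a+O(dL).
$$

All derivatives of this factor are $O(L)$. The labels $x$ have distance at least $\eta^2L$ from the end points of $D_{a,j}$, and $d\le\eta^3$. Repeated integration by parts in $\theta_n$ therefore gives

$$
\Psi^b=1_{D_{a,j}+s_a}(X_n^y)\,\Psi^b+O(L^{-\infty}). \tag{6.4}
$$

This holds uniformly in $\psi$, in the $t_i$ and in $k$, since there are only $O(L)$ labels $x$.

It follows that

$$
\langle\Psi^b,(A\otimes1)\Psi^{b'}\rangle=O(L^{-\infty})\qquad(b\ne b'). \tag{6.5}
$$

Indeed, for different cells the supports in $\theta_n$ are disjoint. For different slices in the same cell, the intervals in (6.4) overlap at most in an end point.

*The removal step.* Now let $b=(a,j)$ be the block from which the next particle is removed. All higher slices are empty, so $\Lambda_a'\le(j/J)\Lambda_a$. By (6.2) and $\sigma=\sigma_0+K*r$, the left end point of $D_{a,j}+s_a$ is at least

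$$
\pi L\sigma(\theta_a)\Big(\frac{2(j-1)}J-1\Big)+\Big(1-\frac{2j}J\Big)\Lambda_a+\pi L'\sigma_0(\theta_a)
\;\ge\;\pi(L'-L)\sigma_0(\theta_a)-C\eta L .
$$

This exceeds $\eta L$ if $C_1$ is large enough. Hence Lemma 6.2 applies with $t=\eta L$ and $\Phi=\Psi^b$. Together with (6.4) and (6.5), it gives

$$
\langle\Psi,A\Psi\rangle=\frac n{n_b}\langle\Psi^b,A\Psi\rangle=\frac n{n_b}\langle\Psi^b,(A\otimes1)\Psi^b\rangle+O(L^{-\infty}).
$$

The main term is an average, over $\theta_n\in I_a$, of expectation values in the normalized vectors $\Psi^b(\,\cdot\,,\theta_n)$. Since

$$
G_n=G_{n-1}\prod_{i<n}e^{i\vartheta(\theta_n-\theta_i)/2},
$$

these vectors again have the form (6.3), with $t_{k+1}=\theta_n$ and $n_b$ decreased by one. After $O(L)$ steps only the vacuum remains, and the total error is $O(L^{-\infty})$.

For $A\in\mathcal M_{L'/2}'$, apply the same argument after the reflection $\Psi\mapsto\Psi(-\theta_n,\dots,-\theta_1)$. This preserves $G_n$, exchanges left and right wedges, and replaces $r(\theta)$ by $r(-\theta)$. ∎

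### 6.4 Pass to strictly localized states

Let $\rho$ be the normalized projection onto $\mathcal V$, and let $\xi\in\mathcal H\otimes\ell^2$ be a purification of it. Lemma 2.1 with $\delta=\eta^2$ provides a length $s$, independent of $L$, and type I factors

$$
\mathcal M_{-L'/2-s}\subset\mathcal N_l\subset\mathcal M_{-L'/2},\qquad
\mathcal M_{L'/2}\subset\mathcal N_r\subset\mathcal M_{L'/2+s}.
$$

They give a factorization $\mathcal H=\mathcal H_l\otimes\mathcal H_m\otimes\mathcal H_r$ with $\mathcal B(\mathcal H_m)\subset\mathcal A_{L'+2s}$.

Let $\Omega_l\in\mathcal H_l$ and $\Omega_r\in\mathcal H_r$ be unit vectors for the minimal projections of Lemma 2.1 in $\mathcal N_l$ and $\mathcal N_r'$. By Lemma 6.3, these projections have expectation $1-O(\eta^2)$ in $\xi$ as well as in $\Omega$. Hence there are unit vectors $\Omega_m\in\mathcal H_m$ and $\xi_m\in\mathcal H_m\otimes\ell^2$ with

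$$
\Omega=\Omega_l\otimes\Omega_m\otimes\Omega_r+O(\eta),\qquad
\xi=\Omega_l\otimes\xi_m\otimes\Omega_r+O(\eta).
$$

The contraction $A=1\otimes|\xi_m\rangle\langle\Omega_m|\otimes1:\mathcal H\to\mathcal H\otimes\ell^2$ has components in $\mathcal A_{L'+2s}$, and $\|A\Omega-\xi\|\le C\eta$.

To control the energy, we smear $A$ in time. Let $f$ be a smooth probability density supported in $[-1,1]$, let $\check f(x)=\int f(t)e^{ixt}dt$, and let $\tau=\eta L$. Define

$$
\tilde A=\int\tau f(\tau t)\,e^{-iE_0t}\,e^{itH}Ae^{-itH}dt,\qquad
B=\big(1-(1-\eta)\tilde A^*\tilde A\big)^{1/2}.
$$

The operator $B$ and the components $\tilde A_i$ of the contraction $\tilde A$ lie in $\mathcal A_{L''}$, where $L''=L'+2s+2/\tau$. We have

$$
\tilde A\Omega=\check f\big((H-E_0)/\tau\big)A\Omega=\xi+O(\eta).
$$

The phase $e^{-iE_0t}$ cancels in the time derivative of $\tilde A^*\tilde A$, so $\|[H,\tilde A^*\tilde A]\|\le C\tau$. Since $B\ge\eta^{1/2}$, it follows that $\|[H,B]\|\le C\eta^{1/2}L$.

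Now consider

$$
\rho'=(1-\eta)\sum_i\tilde A_i|\Omega\rangle\langle\Omega|\tilde A_i^*+B|\Omega\rangle\langle\Omega|B .
$$

Because $(1-\eta)\tilde A^*\tilde A+B^2=1$, this state coincides with the vacuum on $\mathcal A_{L''}'$. Moreover $\|\rho'-\rho\|_1\le\delta'$ with $\delta'=C\eta$.

*Energy.* On the spectral subspace $H\le E_0+L$ we have $\hat w\le CL$, and we use the trace norm bound. On its complement, $\hat w\le C|H-E_0|$. There the first term of $\rho'$ contributes at most $C\tau$, by the decay of $\check f$. The second term contributes at most $C\|HB\Omega\|\le C\eta^{1/2}L$. Thus $\rho'\in\mathcal S_{L''}$, and

$$
\operatorname{Tr}\rho'\hat w\le\operatorname{Tr}\rho\hat w+C\eta^{1/2}L .
$$

*Entropy.* Let $D=\dim\mathcal V$. The spectral projection of $\rho'$ for eigenvalues above $(\delta'D)^{-1}$ has rank less than $\delta'D$. Its expectation is therefore at most $\delta'$ in $\rho$, and at most $2\delta'$ in $\rho'$. Hence

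$$
\operatorname{Ent}(\rho')\ge(1-2\delta')\log D+\log\delta' .
$$

With (6.1), we obtain $P_{L''}(w)\ge L\,\mathcal Y(r)-C\eta^{1/2}L$ for large $L$. Since $L''=(1+O(\eta))L$ and $\eta$ is arbitrary, Proposition 6.1 follows. ∎

## 7 Equilibrium states

### 7.1 Rapidity distribution

For small $|t|$, the function $w+tg$ is a subcritical driving term. Using $\rho_L$ as a trial state gives

$$
P_L(w+tg)\ge P_L(w)-o(L)-t\operatorname{Tr}\rho_L\hat g .
$$

Divide by $L$, let $L\to\infty$, and then let $t\to0$ from either side. Part (i) and Lemma 3.2 give part (ii) of Theorem 4.2.

### 7.2 The KMS condition

Let $\varphi$ be a limit point as in part (iii). It is invariant under spatial translations by construction. We use the Roepstorff–Araki–Sewell theorem [5, Theorem 5.3.15]: $\varphi$ is $\beta$-KMS if and only if

$$
\beta\,\varphi(A^*[H,A])\ge\varphi(A^*A)\log\frac{\varphi(A^*A)}{\varphi(AA^*)} \tag{7.1}
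$$

for all $A$ in the domain of the generator. The smooth local operators form a core, so it suffices to consider these.

Fix such an $A$ and a number $\lambda>0$. For small $t>0$, consider the operation

$$
\Phi(\rho)=B_0\rho B_0+B_1\rho B_1^*,\qquad B_0=(1-tA^*A)^{1/2},\quad B_1=t^{1/2}A .
$$

Let $V=(B_0,B_1):\mathcal H\to\mathcal H\otimes\mathbb C^2$ be the associated isometry, and let $\rho$ have finite entropy and energy. We compare $V\rho V^*$ with $\gamma=\Phi(\rho)\otimes\operatorname{diag}(1,\lambda)$. Their relative entropy equals

$$
\operatorname{Ent}(\Phi(\rho))-\operatorname{Ent}(\rho)-t\log\lambda\,\operatorname{Tr}\rho A^*A .
$$

By monotonicity, it is at least

$$
-\log\operatorname{Tr}\gamma VV^*=-\log\big(1+t\operatorname{Tr}\Phi(\rho)(\lambda AA^*-A^*A)\big).
$$

The energy changes by $t\operatorname{Re}\operatorname{Tr}\rho A^*[H,A]+O(t^2)$. For $\mathcal F(\rho)=\operatorname{Ent}(\rho)-\beta\operatorname{Tr}\rho H$, we therefore obtain

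$$
\mathcal F(\Phi(\rho))-\mathcal F(\rho)\ge t\operatorname{Tr}\rho Z-Ct^2, \tag{7.2}
$$

where $C$ is independent of $\rho$ and

$$
Z=(1+\log\lambda)A^*A-\lambda AA^*-\beta\operatorname{Re}\big(A^*[H,A]\big).
$$

Choose a spacing $\ell$ larger than the localization region of $A$. Apply to $\rho_L$ the translates of $\Phi$ by $y_0+k\ell$, for all $k$ such that they are localized in the double cone of length $L$. The resulting state is still in $\mathcal S_L$. By locality, the operation at one site does not change the expectation of $Z$ at another. Adding the inequalities (7.2) and using asymptotic optimality, we find

$$
t\sum_k\operatorname{Tr}\rho_L\,\alpha_{y_0+k\ell}(Z)\le o(L)+Ct^2L .
$$

Average over $y_0\in[0,\ell]$, pass to the limit point, and let $t\to0$. This gives $\varphi(Z)\le0$. Taking the supremum over $\lambda$ yields (7.1) with the real part on the left.

Finally, insert $A=1+isB$ with $B$ self-adjoint and $s\to0$ from either side. This shows $\varphi([H,B])=0$. Applied to $B=A^*A$, it shows that $\varphi(A^*[H,A])$ is real. Hence (7.1) holds, and the proof of Theorem 4.2 is complete. ∎

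## 8 Examples

### 8.1 The critical temperature

**Proposition 8.1.** *The critical value $\beta_*$ is finite. It vanishes if and only if $\int K\le1$.*

*Proof.* For large $\beta$ we have $\|K\|_\infty\int e^{1-\beta E}\le1$, and induction gives $Y_k\le e^{1-\beta E}$. Hence $\beta_*<\infty$.

If $\int K\le1$, put $c_\beta=-\log(1-e^{-\beta\mu})$. Induction gives

$$
Y_k\le c_\beta,\qquad Y_k\le e^{c_\beta-\beta E}, \tag{8.1}
$$

so $P(\beta E)<\infty$ for all $\beta>0$.

If $\int K>1$, there are $\lambda>1$ and a nonzero $\psi\ge0$ of compact support with $K*\psi\ge\lambda\psi$. Indeed, take the top eigenfunction of $K*$ restricted to a long interval. A solution of (3.2) satisfies $Y\ge K*Y-\beta E$, and so

$$
(\lambda-1)\int\psi Y\le\beta\int\psi E .
$$

For small $\beta$ this contradicts $Y\ge\log(1+e^{-\beta E})$. ∎

The basic examples are built from

$$
S_s(\theta)=\frac{\sinh\theta-is}{\sinh\theta+is},\qquad K_s(\theta)=\frac{s\cosh\theta}{\pi(\sinh^2\theta+s^2)},\qquad\int K_s=1 .
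$$

This is the sinh-Gordon model for $0<s\le1$ and the staircase model [23] for $s>1$. These models, and the Ising model $S=-1$, thus have KMS states at every temperature.

A product of two or more factors $S_s$, with the sign chosen so that $S(0)=-1$, has $\beta_*>0$. For such models, Theorem 4.2 shows that the singularity of the Bethe ansatz equation studied in [10] is a property of the local theory: above the temperature $1/\beta_*$, the pressure is infinite.

### 8.2 Sinh-Gordon type: the central charge

The following is a rigorous version of the dilogarithm argument of [22].

**Proposition 8.2.** *For $S=S_s$, we have $\lim_{\beta\to0}\beta P(\beta E)=\pi/6$. Thus $p\sim\pi c/(6\beta^2)$ with $c=1$.*

*Proof.* Let $T=-\log(\beta\mu)$ and $g(x)=-\log(1-e^{-x})$. Equation (3.2) for $Y=Y^\beta$ reads

$$
Y-K*Y=g(Y)-\beta E . \tag{8.2}
$$

*Size of the solution.* Comparing the iterations (3.1) gives $Y^\beta(\theta)\ge Y^{\beta e^{|\theta|}}(0)$. Inserted in (3.2), this shows that $x=\lim_{\beta\to0}Y^\beta(0)$ satisfies $x\ge\log(1+e^x)$, so $x=\infty$. Hence $Y$ is uniformly large on $|\theta|\le T-R$ when $R$ is large.

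The function $xg(x)$ is bounded, tends to zero at infinity, and is at most $C\sqrt x$. Using (8.1) for $|\theta|\ge T+2\log T$, we conclude that $\int Yg(Y)=o(T)$.

*Size of its gradient.* Multiplying (8.2) by $Y$ gives

$$
\mathcal E:=\iint K(\theta-\theta')\,(Y(\theta)-Y(\theta'))^2\,d\theta\,d\theta'\le2\int Yg(Y)=o(T).
$$

We have $Y'=\nu(K'*Y-\beta E')$ with $\nu=1-e^{-Y}$. Since $|K'|\le CK$ and $\int K'=0$, it follows that $\|K'*Y\|_2^2\le C\mathcal E$. By (8.2),

$$
\|\nu\beta E\|_2\le\|\nu g(Y)\|_2+\mathcal E^{1/2},
$$

and $(\nu g(Y))^2\le CYg(Y)$. Thus $\|Y'\|_2^2=o(T)$.

*The limit.* Let $\chi$ increase smoothly from 0 at $\theta=0$ to 1 at $\theta=T/2$, with $\chi'\le C/T$. Multiply (8.2) by $\chi Y'$ and integrate. This gives

$$
\beta\int(\chi E)'\,Y=\int\chi'(\theta)\int_0^{Y(\theta)}g(x)\,dx\,d\theta+Q,\qquad Q=\int\chi Y'\,(Y-K*Y).
$$

The first term on the right tends to $\int_0^\infty g=\pi^2/6$. By (8.1), the left-hand side is $\beta\int_0^\infty EY+o(1)$.

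To estimate $Q$, write $[f]=f(\theta)-f(\theta')$ and $\bar f=\frac12(f(\theta)+f(\theta'))$. Symmetrization and integration by parts along $\partial_\theta+\partial_{\theta'}$ give

$$
Q=-\tfrac14\iint K\,\overline{\chi'}\,[Y]^2+\tfrac12\iint K\,[\chi]\,[Y]\,\overline{Y'} .
$$

Hence $|Q|\le CT^{-1}(\mathcal E+\mathcal E^{1/2}\|Y'\|_2)\to0$. Since $Y$ is even,

$$
\beta P(\beta E)=\frac\beta\pi\int_0^\infty EY\longrightarrow\frac\pi6 . \qquad ∎
$$

## 9 Conclusions and outlook

We have derived the thermodynamic Bethe ansatz from the local algebras of the scalar factorizing scattering models with regular $S$ and $S(0)=-1$. The derivation uses neither a quantization condition in finite volume nor the convergence of a form factor series. It determines the pressure, the equilibrium rapidity distribution and the limiting temperature, and it produces KMS states.

Some questions remain open. As in [7], our KMS states are defined on the algebra of observables that are continuous under translations. We have not shown that they are locally normal or unique, and we have not proved the upper bound at $\beta=\beta_*$ when $P(\beta_*E)$ is finite. It would also be desirable to express their expectation values through the expansion coefficients of [3, 9], particularly for the explicit observables of [4]. The case $S(0)=+1$, bound states and non-diagonal scattering are not covered.
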